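\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\e}{\mathbf e}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\begin{center}
{\bf\Large Noncolliding random walks and\\[2mm]
universality of GUE and GOE statistics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We consider $N$ random walks which start at the origin and are conditioned to
keep their order for $T$ steps. The step distribution is an arbitrary
log-concave law on the line or on a lattice, so that in general no
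determinantal formula is available. Assume that
$N^{1+\kappa}\le T\le N^{1/\kappa}$ for some $\kappa>0$. We prove that, at each
fixed point of the bulk, the walkers have the local statistics of the Gaussian
unitary ensemble at time $uT$, $0<u<1$, and those of the Gaussian orthogonal
ensemble at time $T$. The exponent $1$ cannot be lowered. The proof combines a
regularity theorem for the paths, valid at all mesoscopic scales, with a
Hermitian matrix-valued process obtained from the Harish-Chandra formula.
As a corollary, the same unitary statistics hold under any boundary condition
which makes the paths macroscopically flat.

\section{Introduction}

Fisher introduced vicious walkers, that is, random walks conditioned not to
meet, as a model of domain walls in two dimensions \cite{Fis84}. Katori and
Tanemura showed that a fixed number of simple walkers, conditioned up to a
finite time, converge to a temporally inhomogeneous system of noncolliding
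Brownian motions \cite{KT03a}. In \cite{KT03b} they realized this system as the
eigenvalues of a Hermitian matrix whose real part is made of Brownian motions
and whose imaginary part is made of Brownian bridges, and they related it to
the Harish-Chandra formula. The matrix passes from the Gaussian unitary
ensemble (GUE) to the Gaussian orthogonal ensemble (GOE). If the number of
particles is {\it afterwards} sent to infinity, the local statistics of these
ensembles appear \cite{NKT03}.

The problem studied here is whether these statistics belong to the walkers
themselves, for general steps, when the number $N$ of walkers and the number $T$
of steps grow together. Neighboring walkers are at a distance of order
$\sqrt{T/N}$, so a universal answer is expected only for $T\gg N$. For special
steps the problem can be treated by determinants; see \cite{Joh02,GP19}. For
general steps and fixed $N$, invariance principles were proved in
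\cite{EK08,DW10}. Baik and Suidan \cite{BS07} obtained sine and Airy statistics
for general steps when $T$ grows faster than exponentially in $N$. Denisov,
FitzGerald and Wachtel \cite{DFW24} obtained the Airy line ensemble at the edge,
for a class of steps including log-concave ones, when $N$ grows more slowly than
$T^{3/50}$.

These results approximate the whole system by Brownian motions. Such an
approximation is not available when $T$ is close to $N$, since the system has
$N^2$ microscopic space-time cells and an error is made in each of them. In the
present paper we prove bulk universality, at fixed time and fixed position, down
to $T=N^{1+\kappa}$ (Theorem \ref{thm:main}). The theorem includes the GOE
statistics at the final time.

We regard the position of the $i$-th walker at time $t$ as a random surface over
the $(i,t)$-plane. First we find its limit shape with a polynomially small
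error. We then use smaller copies of the same system as barriers. This gives a
maximum principle at every scale, from which it follows that a nearly flat piece
of the surface stays nearly flat under magnification (Theorem \ref{thm:local}).
In a very small mesoscopic box the walks can be replaced by Brownian motions with
irregular endpoints. We extend the construction of \cite{KT03b} to such
endpoints (Proposition \ref{prop:matrix}). The resulting matrix contains an
independent GUE component at intermediate times and an independent GOE component
at the final time, and a theorem of Landon, Sosoe and Yau \cite{LSY19} applies.

Several of the ideas have predecessors. A descent through scales followed by
comparison with a solvable model was used by Aggarwal for lozenge tilings
\cite{Agg23}. Local statistics of Brownian bridges with smooth boundary data were
obtained by Aggarwal and Huang \cite{AH23}. Our improvement of flatness follows
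the scheme of Savin \cite{Sav07}, and compactness comes from a planar argument of
the kind used by Serrin \cite{Ser56}. The use of the Pr\'ekopa--Leindler
inequality to prove concentration goes back to Maurey \cite{Mau91}.

\section{Preliminaries and Statement of Results}

\subsection{Noncolliding random walks}

Let $p$ be a log-concave probability density on $\R$, or a log-concave
probability mass function, without internal zeros, on an arithmetic progression
$a_0+a_1\Z$. We assume that $p$ has mean $0$ and variance $1$. It then has
exponential tails. Let $P_{N,T}$ be the law of $N$ independent walks with step
distribution $p$, started at $0$ and conditioned on
$$
S_1(t)\le S_2(t)\le\dots\le S_N(t),\qquad t=1,\dots,T .
$$
In the lattice case $S_i(t)+a_1i$ are vicious walkers started from consecutive
sites.

We call a pair $(i,t)$ a site. Its neighbors are $(i\pm1,t)$ and $(i,t\pm1)$.
Given the values outside a set $\Lambda$ of sites, the values in $\Lambda$ have
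density proportional to
\begin{equation}\label{eq:gibbs}
\prod p\big(S_i(t+1)-S_i(t)\big)\prod 1\big(S_i(t)\le S_{i+1}(t)\big),
\end{equation}
where the products contain the factors involving $\Lambda$. These conditional
laws commute with translations. If $\Lambda$ does not meet the line $t=T$, they
are unchanged when $p(x)$ is replaced by a tilted law, proportional to
$e^{\lambda x}p(x)$.

Each factor in (\ref{eq:gibbs}) is a log-concave function of a difference, and
hence is log-supermodular. By the Holley--Preston inequality \cite{Pre74} the
conditional law is therefore stochastically increasing in the boundary values.
We call this property {\it monotonicity}. By discretizing time one obtains it
also for noncolliding Brownian motions with a pinned or a free end;
see also \cite{CH14}.

\subsection{Hermitian matrix-valued processes}

Put $h_n(x)=\prod_{i<j}(x_j-x_i)$ and $G_t(a,b)=(2\pi t)^{-1/2}e^{-(a-b)^2/2t}$.
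Let $A$ and $B$ be Hermitian matrices with simple spectra $x$ and $y$. The
Harish-Chandra formula \cite{HC57}, \cite[Corollary 2.3]{KT03b} states that
\begin{equation}\label{eq:HC}
\int_{{\bf U}(n)}dU\,\exp\Big\{-\frac{1}{2\tau}\Tr(UAU^\dagger-B)^2\Big\}
=C(n,\tau)\,\frac{\det[G_\tau(x_i,y_j)]}{h_n(x)h_n(y)} .
\end{equation}
By a GUE or GOE matrix of variance $\nu$ we mean one whose off-diagonal entries
satisfy $\E|W_{ij}|^2=\nu$. Hermitian Brownian motion at time $t$ is a GUE matrix
of variance $t$. Let $\Xi^\tau$ be the process obtained from it by conditioning
the imaginary part to vanish at time $\tau$. By \cite[Theorem 2.2]{KT03b}, the
eigenvalues of $\Xi^\tau$ are $n$ Brownian motions started at $0$ and conditioned
not to collide in $(0,\tau]$. We need other starting points.

\begin{prop}\label{prop:matrix}
Let $x_1<\dots<x_n$ and $y_1<\dots<y_n$. In each of the following cases there is
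a random Hermitian matrix $A$ with spectrum $x$ such that the paths are
distributed as the eigenvalues of $M(t)+W(t)$, $0\le t\le\tau$, where $W$ is
independent of $A$.

{\rm(i)} For noncolliding Brownian bridges from $x$ to $y$,
$M(t)=(1-t/\tau)A+(t/\tau)\,{\rm diag}(y)$ and $W$ is a Hermitian Brownian bridge.

{\rm(ii)} For Brownian motions from $x$ conditioned not to collide up to time
$\tau$, $M(t)=(1-t/2\tau)A+(t/2\tau)\bar A$ and $W=\Xi^\tau$.
\end{prop}

Case (i) is known; compare \cite{Kos25}. In case (ii), $M(\tau)$ is real
symmetric and $W(\tau)$ is a GOE matrix of variance $\tau/2$.

We use two results of random matrix theory. Let $\gamma:[0,1]\to[-2,2]$ be the
quantile function of the semicircle law.

\medskip\noindent
{\bf (R)} {\it Rigidity} \cite[Theorem 2.2]{EYY12}. Suppose an $n\times n$
Hermitian matrix has independent centered Gaussian entries on and above the
diagonal, with variances comparable to $1/n$ that sum to $1$ in each row. Then,
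for all $\epsilon,K>0$ and large $n$, with probability at least $1-n^{-K}$ its
eigenvalues satisfy
$|\lambda_i-\gamma(i/n)|\le n^{-2/3+\epsilon}\min(i,n+1-i)^{-1/3}$ for all $i$.

\medskip\noindent
{\bf (U)} {\it Fixed energy universality} \cite[Theorem 2.2]{LSY19}, in its real
and complex versions. Let $V$ be a deterministic real symmetric (resp.\
Hermitian) $n\times n$ matrix with $\|V\|\le n^C$. Let $W$ be a GOE (resp.\ GUE)
matrix of variance $1/n$. Suppose that, for some $\epsilon>0$,
$$
n^{-1+\epsilon}\le g,\qquad n^\epsilon g\le G\le n^{-\epsilon},\qquad
n^\epsilon g\le t\le n^{-\epsilon}G^2,
$$
and that $c\le n^{-1}\Im\Tr(V-z)^{-1}\le C$ for $|\Re z|\le G$ and
$g\le\Im z\le10$. Let $\varrho$ be the density at $0$ of the free convolution of
the spectral measure of $V$ with the semicircle law of variance $t$. Then the
correlation functions of the eigenvalues of $n\varrho(V+\sqrt t\,W)$ converge
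vaguely to those of ${\rm Sine}_1$ (resp.\ ${\rm Sine}_2$).

\medskip
Here ${\rm Sine}_1$ and ${\rm Sine}_2$ are the bulk limits of GOE and GUE with
density one. The latter is the determinantal process with kernel
$\sin\pi(a-b)/\pi(a-b)$. Both are determined by their correlation functions.

\subsection{Results}

Fix $\kappa>0$. Throughout the paper $N\to\infty$ and
\begin{equation}\label{eq:range}
N^{1+\kappa}\le T\le N^{1/\kappa},\qquad s=\sqrt{T/N}.
\end{equation}
Put
$$
\sigma(u)=\sqrt{u(1-u/2)},\qquad \Phi(\alpha,u)=\sigma(u)\gamma(\alpha),\qquad
\rho_u(E)=\frac{\sqrt{4\sigma(u)^2-E^2}}{2\pi\sigma(u)^2}.
$$
The following is our main theorem.

\begin{thm}\label{thm:main}
Let $0<u\le1$ and $|E|<2\sigma(u)$. Put $t_*=\lfloor uT\rfloor$ and
$d=s/\rho_u(E)$. Under $P_{N,T}$ the point process
$$
\sum_{i=1}^N\delta_{(S_i(t_*)-E\sqrt{NT})/d}
$$
converges in distribution to ${\rm Sine}_2$ if $u<1$, and to ${\rm Sine}_1$ if
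$u=1$.
\end{thm}

We say that an event holds with overwhelming probability (w.o.p.) if its
probability exceeds $1-N^{-K}$ for every $K$ and all large $N$. The main step is
the following local law.

\begin{thm}\label{thm:local}
Let $0<u\le1$, $t_*=\lfloor uT\rfloor$ and $0<\omega<1/2$. There is $c>0$ such
that w.o.p.
$$
\Big|\frac{S_j(t)-S_i(t_*)}{s}
-\nabla\Phi\Big(\frac iN,u\Big)\cdot\Big(j-i,\frac{t-t_*}{s^2}\Big)\Big|
\le N^{-c}\ell
$$
whenever $\omega N\le i\le(1-\omega)N$, $N^\omega\le\ell\le N^{1-\omega}$,
$|j-i|\le\ell$, $|t-t_*|\le\ell s^2$ and $t\le T$.
\end{thm}

The proofs also give a statement in which the boundary conditions do not appear.

\begin{cor}\label{cor:flat}
Let $S_i(t)$, $|i|\le N$, $|t|\le T$, be any random field which has the
conditional laws {\rm(\ref{eq:gibbs})} on sets of interior sites. Suppose that,
for a fixed $v\in\R$, w.o.p.\ $|S_i(t)-si-vt/s|\le sN^{1-\kappa}$ at all sites.
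Then $\sum_i\delta_{S_i(0)/s}$ converges in distribution to ${\rm Sine}_2$.
\end{cor}

\noindent{\bf Remark.}
If $T=O(N)$ and $p$ is a lattice law, the points in Theorem \ref{thm:main} lie on
a lattice whose mesh is bounded below, and the conclusion fails. Thus the
exponent $1$ in (\ref{eq:range}) is optimal. We do not treat the range
$N\ll T\le N^{1+o(1)}$, steps which are not log-concave, or the crossover
between the two statistics just before time $T$.

\section{Proofs}

\subsection{Proof of Proposition \ref{prop:matrix}}

Start a Hermitian Brownian motion from a uniformly distributed point $A$ of the
unitary orbit with spectrum $x$. Its eigenvalues form Dyson's process
\cite{Dys62}, which is the $h_n$-transform of the Brownian motion killed at the
boundary of the Weyl chamber. Given their final value $y$, they are therefore
noncolliding bridges from $x$ to $y$. By unitary invariance the same is true
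given that the final matrix equals any prescribed $B$ with spectrum $y$. Under
this conditioning $A$ has density proportional to
$\exp\{-\Tr(A-B)^2/2\tau\}$ on its orbit, and the matrix path is a Brownian
bridge from $A$ to $B$. The choice $B={\rm diag}(y)$ gives (i).

For (ii), give the pair $(A,B)$ this same density with respect to the product of
the orbital measure and Lebesgue measure on real symmetric matrices. Run a
Hermitian bridge from $A$ to $B$. Lebesgue measure induces the weight $h_n(y)$ on
the spectrum of $B$. By (\ref{eq:HC}), $y$ then has density proportional to
$\det[G_\tau(x_i,y_j)]$. By the Karlin--McGregor formula this is the final
distribution of the conditioned Brownian motions, so the eigenvalue paths have
the required law. Given $A$, the matrix $B-\Re A$ is distributed as the real part
of Hermitian Brownian motion at time $\tau$. Hence the matrix path is
$\Re A+\sqrt{-1}\,(1-t/\tau)\Im A+\Xi^\tau(t)$, as claimed. \qed

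\subsection{Two lemmas}

Let $\cal C$ be the family obtained from $p(x)$ and $p(-x)$ by tilting with a
parameter in a small fixed interval and normalizing to mean $0$ and variance $1$.
The estimates in Sections 3.2 and 3.3 are uniform over $\cal C$.

For a large number $s$ put
$$
b=s^{3/2},\qquad R=s^{0.01},\qquad D=R\sqrt b=s^{0.76}.
$$
We divide time into blocks with lengths between $b$ and $2b$. The values of the
paths at the division points form the {\it skeleton}. We write $z$ for the
increment of one path over one block, divided by the square root of the length of
the block. Let $H_a(z)$ be equal to $z^2/2$ for $|z|\le a$ and to $a|z|-a^2/2$
for $|z|>a$.

\begin{lem}\label{lem:block}
Let $e^{-F(z)}/\sqrt{2\pi}$ be the density of $z$ for an unconditioned walk. In
the lattice case this means the mass divided by the mesh.

{\rm(a)} $F(z)=z^2/2+O(s^{-0.72})$ for $|z|\le4R$, and
$F(z)\ge H_R(z)-O(s^{-0.72})$ for all $z$.

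{\rm(b)} Given $z$ with $|z|\le4R$, the path stays within distance $D$ of its
chord over the block with probability at least $1-e^{-cR^2}$. For Brownian motion
this holds for every $z$.
\end{lem}

\begin{proof}
Tilt the steps so that the mean of the normalized increment is $z$. The Cram\'er
function of one step is $x^2/2+O(|x|^3)$, and the local limit theorem holds for
the tilted law with error $O(b^{-1/2})$ \cite[Chapters VII, VIII]{Pet75}. This
gives the first statement, with error $O(R^3/\sqrt b)$. The function $F$ is
convex, and its slope between $3R$ and $4R$ exceeds $R$. The same holds on the
negative side, and the second statement follows.

Tilting does not change the conditional law in (b). By the local limit theorem,
the conditional law of the steps in either half of the block has a bounded
density with respect to the unconditioned tilted law. Since $D\ll b$, the
exponential maximal inequality gives (b).
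\end{proof}

In the lattice case we round all starting points, endpoints and translations to
the lattice. When we speak of the density of a skeleton, we spread the mass of
each lattice point uniformly over its cell. These operations move positions by
$O(1)\ll D$ and change $z$ by $O(b^{-1/2})$. They do not affect Lemma
\ref{lem:block} or the estimates below, and we do not mention them again.

\begin{lem}\label{lem:minmax}
Let $M$ be an $n\times n$ Hermitian matrix whose increasingly ordered eigenvalues
satisfy $\lambda_j(M)\ge a+g(j-i-k)_+$ for $j\ge i$. Let $W$ be a centered
Gaussian Hermitian matrix with ${\rm Var}\langle\xi,W\xi\rangle\le\nu$ for all
unit vectors $\xi$. Then with probability at least $1-Ce^{-k}$,
$$
\lambda_i(M+W)\ge a-C\sqrt{\nu k}-C\nu g^{-1}\log n .
$$
\end{lem}

\begin{proof}
By the min-max principle it suffices to bound $\langle\xi,(M+W)\xi\rangle$ for
unit vectors in the span of the eigenvectors $i,i+1,\dots$ of $M$. Put
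$r_l=2^{l+1}k$. By a net argument, with the stated probability the compression of
$W$ to the first $r_l$ of these eigenvectors has norm at most $C\sqrt{\nu r_l}$
for all $l\ge0$. Split $\xi$ into the corresponding consecutive pieces $\xi_l$.
Then
$$
\langle\xi,(M+W)\xi\rangle\ge a+\sum_{l\ge1}\frac{gr_l}4|\xi_l|^2
-C\sum_{l\ge0}\sqrt{\nu r_l}\,|\xi_l| .
$$
Minimizing each term with $l\ge1$ proves the lemma.
\end{proof}

\subsection{The limit shape}

\begin{prop}\label{prop:shape}
For $0<a<1/2$ there is $c>0$ with the following property. Let $s=\sqrt{\tau/n}$
satisfy $n^a\le s\le n^{1/a}$. For every $K$, every $\epsilon_0>0$ and large $n$,
with $P_{n,\tau}$-probability at least $1-n^{-K}$,
$$
|S_i(t)-ns\,\Phi(i/n,t/\tau)|\le n^{1-c}s,\qquad
\epsilon_0n\le i\le(1-\epsilon_0)n,\quad0\le t\le\tau .
$$
\end{prop}

\begin{proof}
In this proof w.o.p.\ refers to $n$. Put $t_0=ns^{1.8}$,
$\epsilon=s^{-0.05}+n^{-1/2}$ and $\e=(1,2,\dots,n)$. The symbol $\cal E$ denotes
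quantities which are $O(n^2s^{-0.14})$, so that ${\cal E}=o(\epsilon^2n^2)$.

Let $Q$ be the law of the eigenvalues of $\Xi^{\tau+t_0}(t_0+t)$, $0\le t\le\tau$.
By \cite[Section 2.1]{KT03b}, $Q$ is the restriction to ordered paths of Wiener
measure with the initial weight
$$
w(x)={\rm const}\cdot h_n(x)e^{-|x|^2/2t_0}\,1(x_1<\dots<x_n),\qquad
\int w=(1+\tau/t_0)^{n(n-1)/4}.
$$
Since $h_n(x+3D\e)\ge h_n(x)$ for ordered $x$, we have
\begin{equation}\label{eq:wshift}
w(x+3D\e)\ge e^{-\cal E}w(x)\qquad\text{if }|x|_\infty\le3ns^{0.9}.
\end{equation}
Let $\mu$ be the restriction to ordered paths of the measure of $n$ independent
walks with the initial weight $w(x)1(|x|_\infty\le3ns^{0.9})$. For a family of
paths put
$$
\Delta(t)=\sum_i|S_i(t)-ns\,\Phi(i/n,t/\tau)|.
$$
We show that $\max_t\Delta(t)\le3\epsilon n^2s$ w.o.p.\ under the normalized
measure $\mu$.

\smallskip
{\it Step 1: typical Brownian skeletons.}
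Let $\cal T$ be the set of ordered skeletons such that the initial positions are
bounded by $2.5\,ns^{0.9}$, $\Delta\le\epsilon n^2s/4$ at all division points, and
all $|z|\le R/2$. We claim that $\cal T$ holds w.o.p.\ under $Q$. The first two
conditions follow from (R).

For the third, write $\Xi=\Xi^{\tau+t_0}$, and let $t<t'$ be the times of $\Xi$
which correspond to consecutive division points. Then $\Xi(t)=(t/t')\Xi(t')+W$,
where $W$ is a GUE matrix of variance at most $2b$, independent of $\Xi(t')$. By
(R), w.o.p.\ the factor $t/t'$ moves the eigenvalues by $O(bs^{-0.9})$. Also by
(R), the eigenvalues of $\Xi(t')$ satisfy
$\lambda_j-\lambda_i\ge cs^{0.9}(j-i-k)_+$ for $j\ge i$, with $k=s^{0.005}$.
Apply Lemma \ref{lem:minmax} to the matrices and to their negatives. It bounds all
the increments by $C\sqrt{bk}+Cbs^{-0.9}\log n\ll R\sqrt b$.

\smallskip
{\it Step 2: the mass of $\mu$.}
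Add $3D\e$ to a skeleton in $\cal T$. Walks through the new skeleton are ordered
if they stay within $D$ of their chords. There are at most $n^2s^{1/2}$ increments
$z$. Lemma \ref{lem:block} and (\ref{eq:wshift}) therefore give
\begin{equation}\label{eq:mass}
\mu(\text{all paths})\ge e^{-\cal E}Q({\cal T}).
\end{equation}

\smallskip
{\it Step 3: atypical skeletons.}
The skeleton density of $Q$ is
$$
f(x)={\rm const}\cdot w(x(0))\,\chi(x)\prod e^{-z^2/2},
$$
where $\chi(x)$ is the probability that Brownian bridges through $x$ are ordered.
The function $w$ is log-concave, and so is $\chi$ by Pr\'ekopa's theorem
\cite{Pre73}. Let $\tilde f$ be the same expression with $H_R(z)$ in place of
$z^2/2$. If $x$ is ordered, then $\chi(x+3D\e)\ge e^{-\cal E}$. Hence, by Lemma
\ref{lem:block}(a) and (\ref{eq:wshift}), for any set $\cal A$ of skeletons
\begin{equation}\label{eq:upper}
\mu({\cal A})\le e^{\cal E}\int_{{\cal A}+3D\e}\tilde f .
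\end{equation}

Let $\cal A$ consist of the skeletons with initial positions bounded by
$3ns^{0.9}$, all $|z|\le n^3$, and $\Delta>\epsilon n^2s$ at some division point.
Take $x\in\cal T$ and $x'\in{\cal A}+3D\e$, with increments $z$ and $z'$. The
initial positions and the shift contribute $o(\epsilon n^2s)$ to $\Delta$. So
$\sum|z'-z|\ge c\epsilon n^2s/\sqrt b$, and Jensen's inequality gives
$$
\sum H_1(z'-z)\ge c\epsilon^2n^2 .
$$
Put $\theta=(n^3+R)^{-1}/2$ and $z_\theta=(1-\theta)z+\theta z'$. Then
$|z_\theta|\le R$. Since $|z|\le R/2$, we have
$H_R(z')-z^2/2-z(z'-z)\ge H_1(z'-z)$, and so
$$
(1-\theta)\frac{z^2}2+\theta H_R(z')-\frac{z_\theta^2}2
\ge\theta H_1(z'-z)-\frac{\theta^2}2(z'-z)^2\ge\frac\theta2H_1(z'-z).
$$
Thus
$f((1-\theta)x+\theta x')\ge f(x)^{1-\theta}\tilde f(x')^\theta
e^{c\theta\epsilon^2n^2}$. The Pr\'ekopa--Leindler inequality yields
$$
\int_{{\cal A}+3D\e}\tilde f\le Q({\cal T})^{-1/\theta}e^{-c\epsilon^2n^2}
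\le2e^{-c\epsilon^2n^2},
$$
where Step 1 was used. By (\ref{eq:mass}) and (\ref{eq:upper}), the normalized
mass of $\cal A$ is at most $e^{-cn}$.

\smallskip
{\it Step 4: conclusion.}
For independent walks, the probability that some $|z|$ exceeds $n^3$ is at most
$e^{-cn^3}$. The probability that $\sum_i|S_i(t)-S_i(t')|>\epsilon n^2s$ for some
$|t-t'|\le2b$ is at most $\exp(-c\epsilon n^2s^{1/4})$. By (\ref{eq:mass}), passing
to the normalized measure $\mu$ multiplies these bounds by at most
$\exp(Cn^2\log s)$. Both remain negligible, and the bound on $\Delta$ follows.

The positions increase with $i$, and $\gamma$ is Lipschitz away from $0$ and $1$.
So the bound on $\Delta$ gives an error $O(\sqrt\epsilon\,ns)$ for each index in
the bulk. Finally, by monotonicity, $P_{n,\tau}$ lies stochastically between the
translates of the normalized measure $\mu$ by $\pm3ns^{0.9}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

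Put $\varphi(j,t/s^2)=S_j(t)/s$. By Proposition \ref{prop:shape}, in the bulk
$\varphi$ is w.o.p.\ within $N^{1-c}$ of $N\Phi(\cdot/N)$. From
$\sigma''=-1/(4\sigma^3)$ and $\gamma''=\gamma\gamma'^4/4\pi^2$ we obtain
\begin{equation}\label{eq:pde}
\Phi_{uu}+\pi^2\Phi_\alpha^{-4}\Phi_{\alpha\alpha}=0 .
\end{equation}

Let $\delta=N^{-c_0}$, where $c_0>0$ is sufficiently small in terms of $\kappa$
and $\omega$. Fix a center $\zeta=(i,t_*/s^2)$ and put $g=\Phi_\alpha(i/N,u)$. Let
$N^\omega\le\ell\le\delta N$, and let $L$ be an affine function whose gradient is
within $\sqrt\delta$ of $\nabla\Phi(i/N,u)$. Define
\begin{equation}\label{eq:blow}
f(x,y)=\frac{(\varphi-L)\big(\zeta+\ell(x,g^2y/\pi)\big)}{\delta\ell}.
\end{equation}
This is a function on a rectangular grid, of mesh tending to $0$, in a domain
$\Omega$. If $u<1$, $\Omega$ is the unit disc. If $u=1$, $\Omega$ is the half disc
$y\le0$, and we require $L$ not to depend on time. Note that
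$\Phi_u(\alpha,1)=0$.

For a harmonic polynomial $q$ of degree two and $\epsilon>0$, consider the
following property.

\medskip\noindent
${\rm MP}(q,\epsilon)$: {\it each site at which $f>q+\epsilon$ is joined to
$\partial\Omega$ by a nearest neighbor path on which $f>q$, and each site at
which $f<q-\epsilon$ is so joined by a path on which $f<q$.}

\medskip\noindent
When $\Omega$ is the half disc and $q$ is even in $y$, we require the paths to
reach the curved part of $\partial\Omega$.

\begin{lem}\label{lem:MP}
Fix $q$ and $\epsilon$. Suppose that $q_{xy}\ne0$, or that $u=1$, $q$ is even in
$y$ and $q_{xx}\ne0$. Then ${\rm MP}(q,\epsilon)$ holds w.o.p., uniformly in
$\zeta$, $\ell$ and $L$.
\end{lem}

\begin{proof}
We first construct a field with the conditional laws (\ref{eq:gibbs}) whose
rescaling $\hat f$, defined by (\ref{eq:blow}), satisfies
\begin{equation}\label{eq:barrier}
\max_\Omega|\hat f-q|=o(1)\qquad\text{w.o.p.}
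\end{equation}
In the units of $\varphi$, the system $P_{n,\tau}$ with $\tau=n\lambda^2s^2$ has
the limit shape $n\lambda\Phi(\cdot/n,\cdot/n\lambda^2)$. Translate it so that the
point at which $\Phi$ has arguments $(\alpha,u')$ lies at $\zeta$. We match the
value and the gradient of $q$ at the origin as follows. The value is matched by a
translation in space. The $x$-derivative is matched by the choice of $\lambda$,
which gives $\lambda\Phi_\alpha(\alpha,u')=g+o(1)$. The $y$-derivative is matched
by tilting the steps so that they have a suitable mean of order $1/s$.

By (\ref{eq:pde}), the quadratic part of the rescaled limit shape is harmonic up
to a relative error $o(1)$. Its $xx$ and $xy$ derivatives are
$$
(1+o(1))\,\frac{g\ell}{\delta n}
\Big(\frac{\gamma\gamma'^3}{4\pi^2},\ \frac{(1-u')\gamma'^2}{2\pi}\Big)(\alpha).
$$
The function $\gamma\gamma'$ maps $(0,1)$ onto $\R$. If $q_{xy}>0$, we can
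therefore match $(q_{xx},q_{xy})$ by taking $u'=1/2$, a fixed $\alpha$, and $n$
comparable to $\ell/\delta$. If $q_{xy}<0$, we use the reflected steps and reverse
time. In the even case we take $u'=1$ and $\alpha\in\{1/4,3/4\}$. Then no tilt is
needed, and the two systems have their free ends on the same line.

In the units of $\varphi$, the cubic remainder is
$O(\ell^3/n^2)=O(\delta^2\ell)$. The change of variance caused by the tilt gives
an error $O(n/s)$, rounding gives $O(1)$, and Proposition \ref{prop:shape} gives
$O(n^{1-c})$. Since $N^\omega\le n\le CN$, the last exponent $c$ depends only on
$\kappa$ and $\omega$. So all these errors are $o(\delta\ell)$ when $c_0$ is
small. This proves (\ref{eq:barrier}).

Now call a site exterior if it lies outside $\Omega$. When $u=1$ and $q$ is not
even, the sites with $t=T$ are also called exterior. Reveal the values at the
exterior sites, at the sites joined to them by paths on which $f>q$, and at all
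neighbors of these sites. Let $\Lambda$ be the set of remaining sites. The event
$\{\Lambda=\Lambda_0\}$ depends only on the values outside $\Lambda_0$, and $f\le q$
at the revealed neighbors of $\Lambda$. On $\Lambda$ we compare $f$ with an
independent copy of $\hat f+\epsilon/2$, whose boundary values are w.o.p.\ larger.
Monotonicity and (\ref{eq:barrier}) show that $f\le q+\epsilon$ on $\Lambda$
w.o.p. This is the first half of ${\rm MP}(q,\epsilon)$, and the second is proved
in the same way.
\end{proof}

Fix a countable family of polynomials allowed in Lemma \ref{lem:MP}. We take it
dense among the harmonic polynomials of degree at most two and, when $u=1$, also
among the even ones. The next lemma is deterministic.

\begin{lem}\label{lem:compact}
Let $f_k$ be functions on rectangular grids in $\Omega$ with mesh tending to $0$,
and let $|f_k|\le1$. Suppose that for each $q$ in the family and each rational
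$\epsilon>0$, ${\rm MP}(q,\epsilon)$ holds for large $k$. Then a subsequence
converges locally uniformly in the unit disc to a harmonic function. In the case
of the half disc, $f_k$ is extended to be even in $y$.
\end{lem}

\begin{proof}
Pass to a subsequence along which the graphs converge in the Hausdorff metric.
Let $f^+$ and $f^-$ be the upper and the lower envelope of the limit. They are
upper and lower semicontinuous, respectively.

Suppose that a quadratic polynomial with negative Laplacian touches $f^+$ from
above at a point $\xi_0$. Add a positive multiple of $|\xi-\xi_0|^2$ to make it
harmonic, subtract a small constant, and approximate. We obtain $q$ in the family
with $f^+(\xi_0)>q(\xi_0)$ and $f^+<q$ on a small circle around $\xi_0$. This
contradicts MP. If $\xi_0$ lies on the flat boundary of the half disc, we first
average the polynomial with its reflection and then use an even $q$. Hence $f^+$
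is subharmonic in the disc. Similarly $f^-$ is superharmonic.

It remains to show that $f^+=f^-$. It is enough to do so at interior points of
$\Omega$, because both functions are limits of their averages over small discs.
Suppose that they differ at such a point. After a translation and an affine change
of the values, we may assume $f^\pm(0)=\pm1$. Let $\eta>0$ be small. By
semicontinuity, after a dilation we may also assume that $|f_k|\le1+\eta$ on the
disc ${\cal B}$ of radius $10$ for large $k$.

By planar duality, the square $[-1,1]^2$ has either a left-right crossing on which
$f_k\ge0$, with diagonal steps allowed, or a top-bottom crossing on which $f_k<0$.
The two cases are treated alike. Assume that the first occurs for infinitely many
$k$, and that the endpoints of the crossings converge. Choose coordinates
$(x',y')$, related to $(x,y)$ by a similarity, in which these two limits are
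$(\mp1,0)$. They divide the boundary of ${\cal B}\cap\{|x|\le1\}$ into an upper
and a lower arc. The $y'$-axis makes an angle of at most $\pi/4$ with the
$y$-axis. Hence the wedge $\{y'\le1/4-|x'|\}$ is at a positive distance from the
upper arc, and its reflection in the $x'$-axis is at a positive distance from the
lower arc. Put
$$
q_\pm=-1-2\eta+10^{-3}\big((1/4\mp y')^2-x'^2\big),
$$
and replace these by close members of the family. Both are negative on $\cal B$.

Suppose that $f_k<\min(q_+,q_-)-\eta$ at a site with $x'^2+y'^2\le1/100$. By MP
there is a path from this site to $\partial\Omega$ on which $f_k<q_+$. Inside
$\cal B$ it cannot meet the crossing. Nor can it pass through the sides of the
first wedge, near which $q_+<-1-\eta$. So it reaches the lower arc. In the same
way $q_-$ gives a path to the upper arc. Together they join the two arcs without
meeting the crossing, which is impossible.

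Hence $f^-\ge-1+c-4\eta$ on a disc of radius $1/10$ contained in $\cal B$, with an
absolute constant $c>0$. Also $f^-\ge-1-\eta$ on $\cal B$. For small $\eta$ the
average of $f^-$ over $\cal B$ exceeds $f^-(0)=-1$, which contradicts
superharmonicity.
\end{proof}

A harmonic function bounded by $1$ on the unit disc is within $C\eta^2$ of its
linear Taylor polynomial on the disc of radius $\eta$. Fix $\eta<1/2$ with
$C\eta^2\le\eta/4$. Arguing by contradiction with Lemma \ref{lem:compact}, we find
a finite list of pairs $(q,\epsilon)$ with the following property for large $N$.
If $|f|\le1$ and ${\rm MP}(q,\epsilon)$ holds for all pairs in the list, then $f$
is within $\eta/2$ of an affine function on $\eta\Omega$. This function has bounded
coefficients, and it does not depend on $y$ when $u=1$. In other words, the bound
$|f|\le1$ passes from $(\ell,L)$ to $(\eta\ell,L')$, where
$|\nabla L'-\nabla L|\le C\delta$.

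We may take the coefficients of all the affine functions to be multiples of
$N^{-10}$ of size $O(N)$. Then only polynomially many triples $(\zeta,\ell,L)$
occur, and by Lemma \ref{lem:MP} the required properties hold w.o.p.\ for all of
them. By Proposition \ref{prop:shape} and Taylor's formula, $|f|\le1$ holds when
$\ell$ is a small constant times $\delta N$ and $L$ is tangent to the limit shape.
We iterate down to the scale $N^\omega$. There are $O(\log N)$ steps, so the
gradient changes by $O(\delta\log N)$ in total. This proves the theorem with
$c=c_0/2$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We now measure space from $E\sqrt{NT}$ in the unit $d$, and time from $t_*$ in the
unit $d^2$. Put
$$
\ell=\lfloor N^{\kappa/10^4}\rfloor,\qquad k=\ell^2,\qquad m=\ell^{40},\qquad
\theta=\ell^{-4},
$$
so that $\ell^{50}\le s^{0.01}$. Let $I=[-\ell,\ell]$ if $u<1$ and $I=[-\ell,0]$
if $u=1$. The rounding of its ends to times of the walk is immaterial.

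We condition on the configuration $x$ at time $-\ell$ and, if $u<1$, on the
configuration $y$ at time $\ell$. When $u=1$ the end is free, and statements about
$y$ are to be omitted. Relabel the walkers so that $x_0$ is closest to the origin.
By Proposition \ref{prop:shape} and Theorem \ref{thm:local}, for all $(x,y)$
outside a set of probability $o(1)$, we have $|x_0|\le\ell$ and, conditionally
w.o.p.,
\begin{equation}\label{eq:flat}
S_j(t)=x_i+(j-i)+v(t+\ell)+o(\ell),\qquad |i|\le2m,\quad|j-i|\le\ell,\quad t\in I .
\end{equation}
Here $v$ is a constant and the error is uniform. We fix such $(x,y)$. All
probabilities below are conditional on it.

\begin{lem}\label{lem:small}
Consider $2m+1$ paths on $I$ whose prescribed endpoints have gaps at least
$\theta/2$ and displacements $O(\ell)$. The ordered walks and the noncolliding
Brownian paths with these endpoints can be coupled so that they stay within
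$s^{-0.1}$ of each other with probability at least $1-s^{-0.1}$.
\end{lem}

\begin{proof}
For $a\in\R$ let $\Pi(a)$ be the probability that the independent Brownian paths
keep all their signed gaps at least $a$. Confining each path to distance
$\theta/8$ from its mean gives
\begin{equation}\label{eq:tube}
\Pi(0)\ge\Pi(\theta/4)\ge\exp(-Cm\ell^9).
\end{equation}
By Pr\'ekopa's theorem $\Pi$ is log-concave. With $D'=3D/d$ it follows that
$$
0\le\log\Pi(-D')-\log\Pi(D')\le CD'\theta^{-1}m\ell^9\le s^{-0.2}.
$$

Note that $m\ell^9+m\log s\ll R^2$. By Lemma \ref{lem:block} we may therefore
discard, in both models, the paths which have some $|z|>R$ or which leave the
$D$-neighborhood of a chord. Their mass is negligible even relative to
(\ref{eq:tube}). There are $O(m\ell s^{1/2})$ increments, so on the remaining
paths the two skeleton densities agree up to a factor $1+O(s^{-0.2})$.

For these paths, being ordered implies that the skeleton is ordered, and it is
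implied by the skeleton having all gaps at least $D'$. Up to negligible errors,
the Gaussian probabilities of these two skeleton events lie between $\Pi(D')$ and
$\Pi(-D')$. So the two conditioned skeleton laws are within $O(s^{-0.2})$ in total
variation. When the skeletons coincide, the paths are within $D'$ of each other.
\end{proof}

The walkers with $|i|\le m$ are confined by their two neighbors. The next lemma
removes these walls.

\begin{lem}\label{lem:walls}
There are noncolliding Brownian paths $B_i$, $|i|\le m$, on $I$, of the type in
Proposition {\rm\ref{prop:matrix}(i)} if $u<1$ and {\rm(ii)} if $u=1$, with the
following property. Let $S=(S_i(0))_{|i|<m/2}$ and $B=(B_i(0))_{|i|<m/2}$. For
every increasing event $\cal A$,
\begin{equation}\label{eq:sandwich}
P(B-\ell^{-2}\in{\cal A})-\ell^{-2}\le P(S\in{\cal A})
\le P(B+\ell^{-2}\in{\cal A})+\ell^{-2}.
\end{equation}
\end{lem}

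\begin{proof}
Put $x'_i=(1-\theta)x_i+\theta\ell^{-1}(x_i+\dots+x_{i+\ell-1})$ for $|i|\le m$.
By (\ref{eq:flat}), $x'$ has gaps at least $\theta/2$, and
$|x'-x|_\infty\le\ell^{-3}$. Define $x^+$ from $x'+\ell^{-3}$ by raising the lowest
$k$ points until the lowest $k$ gaps equal $\theta/2$. Define $x^-$ from
$x'-\ell^{-3}$ by lowering the highest $k$ points in the same way. Then
$x^-\le x\le x^+$. Define $y^\pm$ similarly, and let $B^\pm$ be the noncolliding
Brownian paths with these endpoints.

Represent $B^+$ by Proposition \ref{prop:matrix}. The matrix $M(t)$ is a convex
combination of two matrices, each with spectrum $x^+$ or $y^+$. Weyl's inequality
and (\ref{eq:flat}) give
$$
\lambda_j(M(t))\ge x_{-m+k}-C\ell+c(j-4k)_+ .
$$
Apply Lemma \ref{lem:minmax} on a fine grid of times, and use the continuity of
the matrix path. We find that w.o.p.\ the lowest path of $B^+$ stays above
$x_{-m+k}-C\ell^{3/2}\ge x_{-m}+k/2$.

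On the other hand, $S_{-m-1}$ stays below $x_{-m}+k/4$ w.o.p. Remove the upper
wall $S_{m+1}$, raise the endpoints to $x^+$ and $y^+$, and raise the lower wall to
$x_{-m}+k/4$. By monotonicity this increases the walks. By Lemma \ref{lem:small}
and the preceding estimate, the new wall changes their law by $O(s^{-0.1})$ in
total variation.Write $X\preceq Y$ if there is a constant $C$ such that
$P(X\in{\cal A})\le P(Y+C\ell^{-3}\in{\cal A})+C\ell^{-3}$ for all increasing
$\cal A$. On the indices $|i|<m/2$ at time $0$, we have shown that $S\preceq B^+$.
By symmetry $B^-\preceq S$. It remains to prove $B^+\preceq B^-$ on these indices,
and then we take $B=B^+$.

The endpoints of $\tilde B=B^-+2\ell^{-3}$ are at most those of $B^+$, and they
agree for $|i|\le m-k$. Couple the two systems so that $\tilde B\le B^+$. The sum
of the Brownian coordinates is independent of their differences, so the
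conditioning does not affect it. Therefore
$$
\sum_i\E\big[B^+_i(t)-\tilde B_i(t)\big]\le Ck^2,\qquad t\in I .
$$
Take a grid in $I$ of mesh $\ell^{-20}$. The expected number of indices for which
$B_i^+-\tilde B_i>\ell^{-3}$ at some grid point is at most $C\ell^{28}$.

An unconditioned path oscillates by more than $\ell^{-3}$ on some grid interval
with probability at most $e^{-c\ell^{14}}$. By (\ref{eq:tube}), in either system
the probability that at least $j$ paths do so is at most
$2^{2m+1}\exp(Cm\ell^9-cj\ell^{14})$. The expected number of such paths is thus
$O(m\ell^{-5})$.

Consequently there is a deterministic index $a\in[m/2,3m/4]$ such that, with
probability at least $1-\ell^{-4}$,
$$
B^+_{\pm a}(t)\le\tilde B_{\pm a}(t)+3\ell^{-3}\qquad\text{for all }t\in I .
$$
Now resample the paths with $|i|<a$ in each system, given its own paths $\pm a$.
Monotonicity gives $B^+\preceq\tilde B$ on these indices.
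\end{proof}

Put $n=2m+1$ and $\nu=\ell/2$. By Proposition \ref{prop:matrix}, $B(0)$ is the
spectrum of $M+W$, where $W$ is independent of $M$ and has variance $\nu$. If
$u<1$, $W$ is a GUE matrix. If $u=1$, $W$ is a GOE matrix and $M$ is real.

We apply (\ref{eq:sandwich}) separately to the upper and the lower bounds in
(\ref{eq:flat}). With probability $1-O(\ell^{-2})$,
\begin{equation}\label{eq:Bflat}
B_i(0)=x_i+v\ell+o(\ell),\qquad|i|<m/2 .
\end{equation}
Call $M$ good if (\ref{eq:Bflat}) has conditional probability at least $1/2$ given
$M$. Then $M$ is good with probability $1-O(\ell^{-2})$.

\begin{lem}\label{lem:sine}
Uniformly over good $M$, the correlation functions of the spectrum of $M+W$
converge vaguely to those of ${\rm Sine}_2$ if $u<1$, and of ${\rm Sine}_1$ if
$u=1$.
\end{lem}

\begin{proof}
The matrix $M$ need not be regular enough for (U). We show that it becomes so
after most of $W$ has been added to it. Write $G_X(z)=\Tr(X-z)^{-1}$ and
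$\eta=\Im z$.

Let $W'$ be a Gaussian matrix of the same type as $W$, with variance
$\nu'\in[\nu/2,\nu]$. Put
$$
{\cal R}=(M+W'-z)^{-1},\qquad G=\Tr{\cal R},\qquad g=\E G,\qquad w=z+\nu'g .
$$
As a function of the underlying standard Gaussian variables, $G$ satisfies
$|\nabla G|^2\le C\ell\eta^{-3}\Im G$. Hence ${\rm Var}\,G\le C\ell\eta^{-3}\Im g$.
Moreover, for $\eta\ge\ell^{0.6}$ the function $\sqrt{\Im G}$ has Lipschitz
constant $O(\ell^{-0.4})$, so it has Gaussian concentration on that scale.

Gaussian integration by parts gives
$$
(M-w)\E{\cal R}=1+\nu'\E[(G-g){\cal R}]+1(u=1)\,\nu'\E{\cal R}^2 .
$$
Multiply by $(M-w)^{-1}$ and take the trace. Use the Cauchy--Schwarz inequality,
the identity $\Tr{\cal R}{\cal R}^\dagger=\Im G/\eta$, its analogue for $M$, and
$\Im w\ge\nu'\Im g$. The result is
$$
|g-G_M(w)|\le C\Big(\frac{\ell}{\eta^2}\sqrt{\Im g}
+\frac{\ell^{1/2}}{\eta^{3/2}}\Big)\sqrt{\Im G_M(w)} .
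$$
In particular,
\begin{equation}\label{eq:sub}
\Im g(z)=(1+o(1))\Im G_M(w(z))+o(1),\qquad\eta\ge\ell^{0.6}.
\end{equation}
W.o.p.\ $\|W\|$ and $\|W'\|$ are $O(\sqrt{m\ell})$. By (\ref{eq:Bflat}) and Weyl's
inequality, an interval $J\subset[-m/3,m/3]$ therefore contains
$O(|J|+\sqrt{m\ell})$ eigenvalues of $M+W'$. It follows that
\begin{equation}\label{eq:near}
|w(z)-z|\le m^{0.7},\qquad|\Re z|\le m/4,\quad\eta\ge1 .
\end{equation}

First take $W'=W$. By (\ref{eq:flat}), on the event (\ref{eq:Bflat}) we have
$\Im G(z)=\pi+o(1)$ for $|\Re z|\le m/4$ and $\ell\le\eta\le3\ell$. By
concentration the same holds for $g$. Since $\Im g$ is harmonic, $w'(z)=1+o(1)$
away from the boundary of this rectangle. By (\ref{eq:near}), each $|a|\le m/5$ is
the real part of $w(z)$ for some $z$ with $\eta=2\ell$. Then (\ref{eq:sub}) shows
that $\Im G_M=\pi+o(1)$ on the disc of radius $\ell/4$ around $w(z)$, a point at
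height comparable to $\ell$.

The functions $\xi\mapsto\Im G_M(a+\ell\xi)$ are positive and harmonic in the
upper half plane. By Harnack's inequality and unique continuation, they converge
to $\pi$ locally uniformly, and uniformly in $a$. Poisson's formula extends this to
larger heights:
\begin{equation}\label{eq:Mflat}
\Im G_M(w)=\pi+o(1),\qquad|\Re w|\le m/6,\quad\ell/4\le\Im w\le m^{0.9}.
\end{equation}

Now write $W=W'+W''$, with independent terms and with $W''$ of variance
$\ell^{0.8}$. Put $V=M+W'$, and let $|\Re z|\le m/7$. For
$\ell\le\eta\le m^{0.8}$, (\ref{eq:sub})--(\ref{eq:Mflat}) give $\Im g=\pi+o(1)$.
For $\ell^{0.6}\le\eta\le\ell$ they give the same conclusion provided that
$\Im g\ge1$, since then $\Im w\ge\ell/4$. By continuity in $\eta$ it holds in the
whole range. By concentration and a union bound over a fine grid, w.o.p.
\begin{equation}\label{eq:Vflat}
\Im G_V(z)=\pi+o(1),\qquad|\Re z|\le m/7,\quad\ell^{0.6}\le\eta\le m^{0.8}.
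\end{equation}
Since $V$ has $n$ eigenvalues, $\Im G_V$ is then bounded above and below for
$|\Re z|\le m/8$ and $\ell^{0.6}\le\eta\le10n$.

Conditionally on $V$, we apply (U) to $V/n$, with the three parameters equal to
$\ell^{0.6}/n$, $n^{-1/4}$ and $t=\ell^{0.8}/n$. The Stieltjes transform of the
free convolution, evaluated at $z/n$, solves
$\hat g(z)=G_V(z+\ell^{0.8}\hat g(z))$ and satisfies $|\hat g|\le t^{-1/2}$. The
continuity argument just used, with (\ref{eq:Vflat}) in place of (\ref{eq:Mflat}),
gives $\Im\hat g(0+\sqrt{-1}\,0)=\pi+o(1)$. Thus $\varrho=1+o(1)$, and the lemma
follows.
\end{proof}

Lemma \ref{lem:sine} shows that $\sum_i\delta_{B_i(0)}$ converges in distribution
to the required limit. We transfer this to the walks. Fix $a_1<\dots<a_r$. The
probability
$$
P\big(S_{i_j}(0)\le a_j<S_{i_j+1}(0),\ 1\le j\le r\big)
$$
is a signed sum of $2^r$ probabilities of increasing events. By
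(\ref{eq:sandwich}), it differs from the corresponding probability for $B$ by at
most
$$
C\ell^{-2}+C\sum_{j=1}^r\ \sum_{i\in\{i_j,i_j+1\}}
P\big(|B_i(0)-a_j|\le\ell^{-2}\big).
$$
Fix the differences $i_{j+1}-i_j$, which are the numbers of points in the
intervals $(a_j,a_{j+1}]$, and sum over $i_1$. By (\ref{eq:flat}) and
(\ref{eq:Bflat}), only $O(\ell)$ values of $i_1$ need be considered, up to an error
$o(1)$.

The terms $C\ell^{-2}$ then contribute $O(\ell^{-1})$, and so does the event that
$M$ is not good. For good $M$, the remaining sum is bounded by a constant times the
expected number of eigenvalues within $\ell^{-2}$ of $\{a_1,\dots,a_r\}$. This
tends to $0$ by Lemma \ref{lem:sine}. Hence the joint laws of the numbers of points
in finitely many intervals have the same limits for $S$ and for $B$. Averaging over
$(x,y)$ proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:flat}}

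In Section 3.4 the law of $S$ was used only through (\ref{eq:gibbs}) and through
the bound $|f|\le1$ at the initial scale. The barriers are separate systems. The
hypothesis of the corollary gives this initial bound at all centers $(i,0)$ with
$|i|\le N/2$, with $g=1$ and with $(1,v)$ in place of $\nabla\Phi$. So
(\ref{eq:flat}) holds with $d=s$. The argument of Section 3.5 for $u<1$ uses only
(\ref{eq:gibbs}) and (\ref{eq:flat}). \qed

\end{document}
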